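# De Rham sheaves and independence of $\ell$

Claude

*Autonomous unpublished manuscript*

We study the action of the Weil group of a $p$-adic field on cohomology with coefficients in constructible sheaves. An $\ell$-adic and an $\ell'$-adic sheaf are called compatible if the Weil group has the same traces on their stalks. Gabber proved that compatibility is preserved by the six operations over a finite field [Fu]. Zheng proved it over a local field, for $\ell,\ell'\neq p$ [Z]. For $\ell=p$ the traces are defined by Fontaine's functor [Fo]. The comparison with $\ell\ne p$ was known for the constant sheaf, by Ochiai [O], and for sheaves cut out by algebraic correspondences, such as those treated by Saito [Sa1], [Sa2].

Here we settle the remaining case $\ell=p$: compatibility is preserved by the six operations for arbitrary de Rham sheaves, with no assumption of geometric origin. As an application, we obtain independence of $\ell$, including $\ell=p$, for the alternating traces on the cohomology of a Shimura variety of Hodge type, with any level at $p$ and any automorphic coefficients. The results do not concern individual cohomology groups or the monodromy operator.

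We fix an element $\sigma$ of the Weil group and show that its trace on cohomology is a linear function of its traces at the $\sigma$-fixed points, by a rule that does not depend on $\ell$. For a lisse sheaf on a projective curve, we use the $p$-adic monodromy theorem of Diao, Moon and Yao [DMY] and compute on a semi-stable model. That theorem does not cover punctures with unipotent monodromy, which direct images usually have. To treat them, we shrink the Jordan blocks by convolution with Kummer sheaves. We then replace the resulting $p$-adic sheaf by a combination of $\ell$-adic sheaves with the same traces of $\sigma$, and invert the convolution on the $\ell$-adic side.

Section 1 contains the definitions, and Theorems 1 and 2 are stated in Section 2. After a study of direct images in Section 3, we deduce Theorem 1 from Theorem 2 in Section 4. Theorem 2 is reduced to a statement on the affine line in Section 5 and proved in Section 6. Shimura varieties are treated in Section 7. Two statements used on the way, Propositions 1 and 2, are proved in Section 8.

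Several techniques come from earlier work. The comparison of $\ell$-adic and crystalline Lefschetz formulas on one semi-stable model is that of [O], [Sa1], [Sa2]. The twisting in Section 4 is due to Deligne and Lusztig [DL] and is used in [Z]. The extraction of local terms from global traces goes back to Deligne [D1] and Gabber. The effect of convolution on Jordan blocks is due to Katz [Kz]. Theorem 2 resembles the fixed point formula of Hrushovski and Loeser [HL]. The results quoted from [DMY], [DDY], [GY] and [KZ] are cited from preprints and are stated where they are used.

## 1. Traces of the Weil group

Let $K$ be a finite extension of $\mathbb Q_p$, with residue field $k$ of order $p^f$. Let $W_K\subset G_K$ be the Weil group, and let $n:W_K\to\mathbb Z$ send a geometric Frobenius to $1$. A variety is a separated scheme of finite type over $K$.

A *coefficient* is a pair $\lambda=(\ell,\iota)$ of a prime $\ell$, possibly $p$, and an isomorphism $\iota:\bar{\mathbb Q}_\ell\to\mathbb C$. A $\lambda$-adic complex on $X$ is an object of $D^b_c(X,\bar{\mathbb Q}_\ell)$. All traces are regarded as complex numbers by $\iota$.

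Let $V$ be a representation of $G_K$ and let $\sigma\in W_K$. If $\ell\neq p$, then $\mathrm{Tr}(\sigma|V)$ is the usual trace. If $\ell=p$, assume that $V$ is de Rham, with coefficients in a finite extension $E$ of $\mathbb Q_p$. By [Be],
$$D_{pst}(V)=\bigcup_{J\subset G_K\text{ open}}(B_{st}\otimes V)^J$$
is a free $\mathbb Q_p^{nr}\otimes E$-module of rank $\dim V$. The operator $\sigma\varphi^{fn(\sigma)}$ is linear and commutes with $\varphi$, so its trace lies in $E$. We call it $\mathrm{Tr}(\sigma|V)$. We extend the definition by additivity to successive extensions of de Rham representations.

These traces are multiplicative and satisfy $\mathrm{Tr}(\sigma|V^\vee)=\mathrm{Tr}(\sigma^{-1}|V)$. They are the usual traces if the image of $G_K$ is finite. They do not change if $K$ is replaced by a finite extension fixed by $\sigma$. If $G_K$ permutes the terms of a direct sum, only the terms stable under $\sigma$ contribute.

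A lisse $p$-adic sheaf on a smooth variety $U$ is *de Rham* if its stalks at closed points are de Rham. We use two facts.

* If $U$ is connected, one de Rham stalk suffices, and the notion agrees with that of relative $p$-adic Hodge theory [LZ].
* If $V$ is de Rham, then $H^i(U_{\bar K},V)$ is de Rham [DLLZ, Theorem 1.1]. By duality, so is $H^i_c(U_{\bar K},V)$.

A $p$-adic complex on $X$ is *admissible* if $X$ has a finite partition into smooth subvarieties on which each cohomology sheaf is a successive extension of de Rham lisse sheaves. For $\ell\ne p$, every complex is called admissible. Admissibility is stable under cones, direct summands, pull-backs and tensor products.

**Lemma 1.** *For a morphism $g:X\to S$, the functor $Rg_!$ preserves admissibility.*

*Proof.* By noetherian induction, it is enough to prove this over a non-empty open subset of $S$. By dévissage, we may assume that $X$ is smooth and that the complex is a de Rham lisse sheaf $V$. After shrinking $S_{\rm red}$, both $S$ and $g$ are smooth and the $R^ig_!V$ are lisse. Their stalks are de Rham by the second fact. ∎

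Assume $n(\sigma)>0$, and let $K_\sigma\subset\bar K$ be the fixed field of $\sigma$. The closure of $\sigma^{\mathbb Z}$ is isomorphic to $\hat{\mathbb Z}$ and meets the inertia group trivially. Hence $K_\sigma K^{nr}=\bar K$. The field $K_\sigma$ is henselian, with value group $\mathbb Q$ and residue field of order
$$q=p^{fn(\sigma)}=\mathrm{Tr}(\sigma|\bar{\mathbb Q}_\ell(-1)).$$
A *$\sigma$-extension* is a finite extension of $K$ inside $K_\sigma$. We have:

(1.1) *For every finite extension $L/K$, there is a $\sigma$-extension $K'$ such that $LK'/K'$ is unramified.*

For an admissible complex $\mathcal F$ on $X$ and $x\in X(K_\sigma)$, put
$$t_{\mathcal F}(x)=\sum_i(-1)^i\mathrm{Tr}(\sigma|\mathcal H^i(\mathcal F)_x),\qquad T(X,\mathcal F)=\sum_i(-1)^i\mathrm{Tr}(\sigma|H^i_c(X_{\bar K},\mathcal F)).$$
If $X$ is finite, then $T(X,\mathcal F)$ is the sum of the values of $t_{\mathcal F}$. Passing to a $\sigma$-extension changes none of $q$, $t_{\mathcal F}$ and $T$, and we do so freely. In particular, we may arrange that $n(\sigma)=1$.

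Finally, call a lisse sheaf *small* if it has a lattice that is constant modulo $\ell^2$. Its monodromy group is then pro-$\ell$, and no eigenvalue of an element is a root of unity other than $1$. Every lisse sheaf becomes small on a finite étale covering.

## 2. Compatible complexes: Main results

Let $\mathcal F$ and $\mathcal F'$ be admissible complexes on $X$, with coefficients $\lambda$ and $\lambda'$. They are *compatible* if, for every $x\in X(\bar K)$ and every $\sigma\in W_K$ fixing $x$, the alternating traces of $\sigma$ on $\mathcal F_x$ and $\mathcal F'_x$ are equal.

It is enough to check this when $n(\sigma)$ is large. Indeed, choose $\rho\in W_K$ fixing $x$ with $n(\rho)>0$. The difference of the two traces of $\sigma\rho^j$, for $j\in\mathbb Z$, satisfies a linear recurrence with non-zero constant term. If it vanishes for large $j$, it vanishes for all $j$.

**Theorem 0** [Z]. *If $\ell,\ell'\neq p$, the six operations carry compatible complexes to compatible complexes.*

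We remove the restriction on the primes.

**Theorem 1.** *Let $g$ be a morphism of varieties over $K$. For arbitrary coefficients, including $\ell=p$, the functors*
$$g^*,\quad Rg_*,\quad Rg_!,\quad Rg^!,\quad \otimes,\quad R\mathcal Hom$$
*and the Verdier dual $\mathbb D$ preserve admissibility and carry compatible complexes to compatible complexes.*

This includes rationality over a number field $E\subset\mathbb C$. One lets $\iota$ vary among the isomorphisms compatible with $E$, and uses the fact that $E$ is the fixed field of $\mathrm{Aut}(\mathbb C/E)$.

Theorem 1 will follow from a statement about one element of the Weil group at a time.

**Theorem 2.** *Let $\mathcal F_1,\dots,\mathcal F_r$ be admissible complexes on $X$, each with its own coefficient. There is an integer $n_0>0$ such that, for every $\sigma\in W_K$ with $n(\sigma)\ge n_0$ and all $c_i\in\mathbb C$,*
$$\sum_i c_i\,t_{\mathcal F_i}=0\ \text{ on }X(K_\sigma)\quad\Longrightarrow\quad\sum_i c_i\,T(X,\mathcal F_i)=0.\tag{2.1}$$

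For the application, let $M$ be a Shimura variety of Hodge type and neat level, with group $G$ and reflex field $F$. A representation $\xi$ of $G$ over a number field $E$ defines a lisse $E_w$-sheaf $V_w$ on $M$ for each finite place $w$ of $E$. These sheaves are cut out by Hodge cycles, which are not known to be algebraic in general.

**Corollary.** *Let $K$ be a finite extension of a $p$-adic completion of $F$, and let $X\to M_K$ be a morphism of varieties. For $\sigma\in W_K$, the number*
$$\sum_i(-1)^i\mathrm{Tr}(\sigma|H^i_c(X_{\bar K},V_w))$$
*lies in $E$ and is independent of $w$, including $w\mid p$. The same holds for ordinary cohomology.*

*Remark.* Theorem 1 cannot be refined to individual degrees. Let $X=\mathbb G_m/a^{\mathbb Z}$ be a Tate curve. The double covering $\mathbb G_m/a^{2\mathbb Z}\to X$ splits at every closed point. The associated sheaf of rank one is therefore compatible with the constant sheaf, but all its cohomology groups vanish.

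## 3. Direct images along a normal crossing divisor

**Lemma 2.** *Let $X$ be smooth, let $D$ be a divisor with simple normal crossings, and let $j:U=X-D\to X$. Let $V$ be a lisse sheaf on $U$ that is small on $U_{\bar K}$, and de Rham if $\ell=p$.*

(1) *The complex $Rj_*V$ is admissible.*

(2) *Assume $n(\sigma)>0$, and let $x\in D(K)$ lie on exactly $r$ components. Let $C\subset X$ be a smooth curve meeting $D$ only at $x$, and let $j_C:C-\{x\}\to C$. Then*
$$t_{Rj_*V}(x)=(1-q)^{r-1}\,t_{Rj_{C*}V}(x).$$

*Proof.* We first check that, for $\ell=p$, the stalk of $j_*V$ at a closed point $x\in D$ is de Rham. Extend $K$ to make $x$ rational, and take an affine curve $C$ as in (2). Since $H^0_c(C_{\bar K},j_{C*}V)=0$, we have injections
$$(j_*V)_x\subset(j_{C*}V)_x\subset H^1_c((C-\{x\})_{\bar K},V).$$
The last group is de Rham.

Now let $z$ be any point of $D$, lying on $r$ components. By Abhyankar's lemma, the fundamental group of $U\times_X\mathrm{Spec}\,\mathcal O^h_{X,z}$ is an extension of $G_{\kappa(z)}$ by $I=\hat{\mathbb Z}(1)^r$. The action of $I$ is quasi-unipotent by Grothendieck's argument, which applies to every $\ell$ because the $\ell$-adic cyclotomic character of $\kappa(z)$ has infinite image. It is unipotent by smallness.

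Let $N_1,\dots,N_r:V\to V(-1)$ be the logarithms, and let $V_a$ be the common kernel of the monomials of degree $a$ in the $N_i$. These monomials embed $\mathrm{gr}_a=V_{a+1}/V_a$ in a sum of copies of $V^I(-a)$. Moreover,
$$H^i(I,\mathrm{gr}_a)=\mathrm{gr}_a(-i)^{\oplus\binom ri}.$$
Thus $(R^ij_*V)_z$ is a successive extension of subquotients of Tate twists of $(j_*V)_z$. The same holds for the sheaves on a smooth dense open subset of the closure of $z$ where they are lisse. This proves (1) by noetherian induction.

For (2), take $z=x$ and put $s=\sum_a\mathrm{Tr}(\sigma|\mathrm{gr}_a)$. The filtration gives $t_{Rj_*V}(x)=(1-q)^rs$. Its restriction to $C$ gives $t_{Rj_{C*}V}(x)=(1-q)s$. ∎

We deduce the admissibility assertions of Theorem 1. Let $g:U\to X$ be a morphism with $U$ smooth, and let $V$ be lisse and de Rham. Then $Rg_*V$ is admissible. To see this, we pass to a finite étale covering and take a direct summand, so that we may assume $V$ small. By Nagata and Hironaka, $g$ is an open immersion as in Lemma 2 followed by a proper morphism. We conclude by Lemmas 2 and 1.

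The admissible complexes are generated by the $j_!V$, where $j$ is an immersion of a smooth variety. Since $\mathbb Dj_!=Rj_*\mathbb D$, the functor $\mathbb D$ preserves admissibility. The other functors are given by
$$Rg_*=\mathbb DRg_!\mathbb D,\qquad Rg^!=\mathbb Dg^*\mathbb D,\qquad R\mathcal Hom(\mathcal F,\mathcal G)=\mathbb D(\mathcal F\otimes\mathbb D\mathcal G).\tag{3.1}$$

## 4. Twisted coverings and duality

Fix $\sigma$ with $n(\sigma)>0$. The geometric components of a smooth variety that are not stable under $\sigma$ contribute nothing to any trace below. The others are defined over a $\sigma$-extension. We may therefore restrict ourselves to geometrically connected varieties.

Let $U$ be smooth and geometrically connected. Let $U'\to U_{\bar K}$ be a connected finite étale covering that is Galois over $U$. Its Galois group $\tilde G$ over $U$ is an extension of $G_K$ by a finite group $\Gamma$.

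**Lemma 3.** *For each lifting $\tau\in\tilde G$ of $\sigma$, the covering $U'$ has a model $\pi_\tau:U_\tau\to U$ over a $\sigma$-extension, on which $\sigma$ acts as $\tau$. Let $V$ be lisse on $U$, and de Rham if $\ell=p$. For every morphism $g:U\to X$,*
$$T(U,V)=\frac1{|\Gamma|}\sum_\tau T(U_\tau,\pi_\tau^*V),\qquad t_{Rg_*V}=\frac1{|\Gamma|}\sum_\tau t_{R(g\pi_\tau)_*\pi_\tau^*V}.$$

*Proof.* The closure of $\tau^{\mathbb Z}$ maps isomorphically to that of $\sigma^{\mathbb Z}$, so it meets $\Gamma$ trivially. The same holds for its product $H_\tau$ with a sufficiently small open normal subgroup of $\tilde G$. The image of $H_\tau$ in $G_K$ defines a $\sigma$-extension, and we put $U_\tau=U'/H_\tau$.

Let $H$ be $H^i_c(U',V)$, or the stalk at a point of $X(K_\sigma)$ of a higher direct image from $U'$. It is a representation of an open subgroup of $\tilde G$ containing all the $\tau$. The left sides are alternating sums of the traces of $\sigma$ on $H^\Gamma$, and the right sides involve the traces of $\tau$ on $H$. For $\ell=p$, we semi-simplify $H$ and form $D_{pst}(H)$ using small open subgroups of $\tilde G$. This module is independent of $\tau$, and $\tau$ acts by $\tau\varphi^{fn(\sigma)}$. In either case, the average of the operators $\tau$ is one of them composed with the projector onto the $\Gamma$-invariants. ∎

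*Proof of Theorem 1, admitting Theorem 2.* Pull-backs and tensor products clearly preserve compatibility. So does $Rg_!$, by Theorem 2 applied to the fibers. By (3.1), only $\mathbb D$ remains.

We stratify and use $\mathbb Dj_!=Rj_*\mathbb D$. Duals of compatible virtual lisse sheaves are compatible. Hence it suffices to prove
$$t_{Rg_*V}=t_{Rg_*V'}\tag{4.1}$$
for each $\sigma$ with $n(\sigma)>0$. Here $g:U\to X$ has smooth source, and $V,V'$ are compatible virtual lisse sheaves whose $p$-adic terms are de Rham.

By Lemma 3, we may assume that all terms are small on $U_{\bar K}$. Factor $g$ as in Section 3. Proper morphisms have already been treated, so we may assume that $g$ is as in Lemma 2. By Lemma 2 (2), we may further assume that $g$ is the inclusion of a curve $U$ in its smooth compactification $X$.

Put $D=X-U$, and let $\delta$ be the difference of the two sides of (4.1) on $D(K_\sigma)$. The complexes $R\Gamma_c(U_{\bar K},V)$ and $R\Gamma_c(U_{\bar K},V')$ are compatible. By Poincaré duality, so are $R\Gamma(U_{\bar K},V)$ and $R\Gamma(U_{\bar K},V')$. Subtracting gives
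$$\sum_{x\in D(K_\sigma)}\delta(x)=0.\tag{4.2}$$

Fix $x\in D(K_\sigma)$. The field $K_\sigma$ contains a non-square. Over a $\sigma$-extension, choose a rational function $h$ that is invertible along $D$, has $h(x)=1$, and takes a non-square of $K_\sigma$ as its value at every other point of $D(K_\sigma)$. The double covering of $X$ defined by $\sqrt h$ is étale over $D$. Its only $K_\sigma$-points over $D$ are the two points over $x$. Applying (4.2) to this covering gives $2\delta(x)=0$. ∎

## 5. Sheaves on curves

The *depth* of a complex on a smooth curve is defined as follows. Restrict it to a dense open subset where its cohomology sheaves are lisse. The depth is the least $m\geq1$ that bounds the sizes of the Jordan blocks of their geometric local monodromy, at all points of the smooth compactification. The local monodromy is quasi-unipotent, as in Section 3, so depth $1$ means that it is finite.

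From now on $\sigma$ is fixed with $n(\sigma)>0$, and all objects are defined over $\sigma$-extensions.

**Claim 1.** *Assume $q>2\cdot12^m$. Then (2.1) holds on a smooth curve, provided that the $p$-adic complexes among the $\mathcal F_i$ have depth at most $m$.*

Claim 1 implies Theorem 2. Indeed, partition $X$ into affine pieces and extend by zero, so that $X=\mathbb A^d$. Push forward successively along $\mathbb A^d\to\mathbb A^{d-1}\to\cdots\to\mathbb A^0$. Let $m$ bound the dimensions of the stalks of the finitely many complexes so obtained. It is independent of $\sigma$ and bounds the depths on all fibers. If $q>2\cdot 12^m$, Claim 1 on the fibers shows that the linear relation persists at each step. On $\mathbb A^0$ it is the required conclusion.

We start with a formula on a semi-stable model. Assume $n(\sigma)=1$. Let $\mathcal X$ be a projective strictly semi-stable curve over $\mathcal O_K$, with generic fiber $X$ and closed fiber $Y$. Let $\mathcal D\subset\mathcal X$ be a closed subscheme étale over $\mathcal O_K$, and put $U=X-\mathcal D_K$.

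Zariski locally, $\mathcal X$ is étale over $\mathcal O_K[u,v]/(uv-\pi)$ for a uniformizer $\pi$. Since $K_\sigma$ is henselian with value group $\mathbb Q$, every $y\in Y(k)$ is the specialization of a point of $U(K_\sigma)$. Put $m_y=0$ if $y\in\mathcal D$, put $m_y=1-q$ if $y$ is a node, and put $m_y=1$ otherwise.

**Proposition 1.** *Let $V$ be a lisse sheaf on $U$ satisfying one of the following conditions.*

(a) *$\ell\neq p$, and $V$ is small on $U_{K^{nr}}$.*

(b) *$\ell=p$, and $V$ extends to a lisse sheaf on $X$ with semi-stable stalks at all closed points.*

*Then $t_V(x)$ depends only on the specialization $y$ of $x\in U(K_\sigma)$. Writing $t_V(y)$ for this value, we have*
$$T(U,V)=\sum_{y\in Y(k)}m_y\,t_V(y).$$

The proof is postponed to Section 8.

Fix a coefficient $\lambda_0$ with $\ell_0\neq p$. For a smooth curve $U$, let $\mathcal C(U)$ be the $\mathbb C$-span of the functions $t_{\mathcal F}$, where $\mathcal F$ runs through the $\lambda_0$-adic sheaves over $\sigma$-extensions. These spaces are algebras and contain the functions with finite support. They are stable under pull-back, extension by zero, and summation along the fibers of finite maps.

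**Lemma 4.** *For $\mathcal X$ as above, every function on $X(K_\sigma)$ that factors through $Y(k)$ lies in $\mathcal C(X)$.*

*Proof.* First let $\mathcal X=\mathbb P^1$. Let $K_2$ be the unramified quadratic extension of $K$. The torus
$$\mathbb T=(\mathrm{Res}_{\mathcal O_{K_2}/\mathcal O_K}\mathbb G_m)/\mathbb G_m$$
is the complement in $\mathbb P^1$ of the zero locus of the norm form. This form is anisotropic over $k$. Hence $\mathbb P^1(K_\sigma)=\mathbb T(\mathcal O_{K_\sigma})$, and $\mathbb P^1(k)=\mathbb T(k)$ is a group of order $q+1$.

The map $[q+1]:\mathbb T\to\mathbb T$ is finite étale. By Hensel's lemma, a $K_\sigma$-point has $q+1$ rational preimages if it reduces to $1$, and none otherwise. So the trace function of $[q+1]_*\bar{\mathbb Q}_{\ell_0}$ is $q+1$ times the characteristic function of one residue class. Translation gives the other classes.

In general, we may assume $X$ connected. Embed $\mathcal X$ in a projective space, with no coordinate $x_i$ identically zero. Outside a finite set, the specialization of a point is determined by the reductions in $\mathbb P^1(k)$ of the ratios $x_i/x_j$. The assertion follows by taking pull-backs and products. ∎

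Call a lisse sheaf on a curve *elementary* if $\ell\ne p$, or if it is de Rham of depth $1$. We use the following monodromy theorem.

(5.1) [DMY, Theorem 1] *A de Rham local system on a smooth projective curve becomes semi-stable after a finite extension of $K$ and pull-back to a finite covering of the curve. In particular, its stalks at all closed points of the covering are semi-stable.*

**Lemma 5.** *Let $V_1,\dots,V_r$ be elementary sheaves on a smooth curve $U$.*

(1) *There are finitely many $x_j\in U(K_\sigma)$ and $a_j\in\mathbb Q$ such that $T(U,V_i)=\sum_ja_jt_{V_i}(x_j)$ for all $i$.*

(2) *Each $t_{V_i}$ lies in $\mathcal C(U)$.*

*Proof.* We may remove finitely many points. So assume that $U$ is geometrically connected with at least three punctures, and that $n(\sigma)=1$.

Take a finite étale covering on which all the $V_i$ are small. The $p$-adic ones then have trivial local monodromy. They extend to the smooth compactification, where they are de Rham by [LZ]. Apply (5.1), shrink $U$, and take a Galois closure. We obtain a finite étale Galois covering $U_1\to U$ on which each $V_i$ is small and each $p$-adic $V_i$ satisfies (b).

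Apply Lemma 3 to a component $U'$ of $U_{1,\bar K}$. Each $U_\tau$ maps to $U_1$ after a finite extension of the base field. By (1.1), we may take this extension to be unramified. Conditions (a) and (b) descend along unramified extensions, so they hold on $U_\tau$.

By (1.1) again, we may assume that the pointed compactification of $U_\tau$ has stable reduction over an unramified extension. The stable model descends by uniqueness. Make a further $\sigma$-extension of even ramification index and take the minimal resolution. Every edge of the dual graph is then divided into an even number of edges, so adjacent geometric components are never conjugate. The model is therefore strictly semi-stable.

Proposition 1 now applies to all the $V_i$ on every $U_\tau$. The first formula of Lemma 3 gives (1). Lemma 4 and the second formula, with $g$ the identity, give (2). ∎

By Lemma 5 (1), there is a well-defined linear form $\int:\mathcal C(U)\to\mathbb C$ such that $\int t_{\mathcal F}=T(U,\mathcal F)$ for every $\lambda_0$-adic $\mathcal F$. Call an admissible complex $\mathcal F$ on $U$, with any coefficient, *good* if
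$$t_{\mathcal F}\in\mathcal C(U)\qquad\text{and}\qquad T(U,\mathcal F)=\int t_{\mathcal F}.$$
This property is additive, and it is unaffected by changing $\mathcal F$ at finitely many points. Elementary sheaves are good. Indeed, express $t_V$ by $\lambda_0$-adic sheaves using Lemma 5 (2), and apply Lemma 5 (1) to them together with $V$. Hence all complexes with $\ell\neq p$ are good, and so are all admissible complexes of depth $1$.

Fix an embedding $\bar K\subset\mathbb C$. For a complex on $\mathbb A^1$, consider the monodromy of its cohomology sheaves along small positive loops around the finite points and along a large positive circle. We refer to the latter as the monodromy at $\infty$. The complex is *of type $(m,e)$* if the following hold.

* All eigenvalues lie in a set $\Lambda\ni1$ with at most $e$ elements.
* The monodromy at $0$ and at $\infty$ is semi-simple.
* Every Jordan block of size greater than $1$ has eigenvalue $1$ and size at most $m$.

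**Claim 2.** *If $q>12^me$, every admissible complex of type $(m,e)$ on $\mathbb A^1$ is good.*

We show that Claim 2 for $(m,2)$ implies Claim 1 for $m$. Remove finitely many points and pass to constituents, so that the $\mathcal F_i$ are lisse sheaves $V_i$ on a geometrically connected curve $U$, de Rham if $\ell=p$. A relation between the $t_{V_i}$ pulls back to every $U_\tau$. By Lemma 3, we may thus assume that the local monodromy is unipotent.

Let $X$ be the smooth compactification of $U$. A general pencil gives a finite map $h:X\to\mathbb P^1$ that has ramification indices at most $2$ and is étale along $X-U$. Choose the coordinate so that $0,\infty\notin h(X-U)$. The sheaves $(h|_U)_!V_i$ satisfy the same relation and have the same values of $T$. They are of type $(m,2)$, with $\Lambda=\{\pm1\}$, so they are good. Applying $\int$ to the relation gives (2.1).

## 6. Convolution: Proof of Theorem 2

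We prove Claim 2. We may assume $n(\sigma)=1$, so that $K$ contains the $(q-1)$-th roots of unity.

For $\alpha\in\mathbb C$ with $\alpha^{q-1}=1$, let $L_\alpha$ be the summand of $[q-1]_*\bar{\mathbb Q}_\ell$ on $\mathbb G_m$ with monodromy $\alpha$, extended by zero to $\mathbb A^1$. Its stalks have finite Galois image, and its trace function is independent of the coefficient. We write
$$\mathcal F*\mathcal G=R\,\mathrm{sum}_!(\mathcal F\boxtimes\mathcal G)$$
for the additive convolution on $\mathbb A^1$. It preserves admissibility. The next lemma is a variant of results in [Kz, Chapters 3 and 6].

**Lemma 6.** *Let $\mathcal F$ be a sheaf on $\mathbb A^1$ with no non-zero section of finite support. Let $\beta\ne1$ and put $\mathcal W=\mathcal F*L_\beta$.*

(1) *Let $a$ be a finite point, and let $Q$ be the quotient of the nearby stalk of $\mathcal F$ by $\mathcal F_a$. Suppose that a polynomial $P$ kills the monodromy of $Q$. Then the monodromy $\gamma$ of each $\mathcal H^i(\mathcal W)$ at $a$ satisfies $(\gamma-1)P(\gamma/\beta)=0$.*

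(2) *Suppose that the monodromy of $\mathcal F$ at $\infty$ is semi-simple, with eigenvalues $\mu\neq1$. Then that of each $\mathcal H^i(\mathcal W)$ is semi-simple, with eigenvalues among $\beta$ and the $\mu\beta$.*

*Proof.* We work in the complex topology. The stalk $\mathcal W_y$ is the cohomology of $\mathbb P^1$ with coefficients in $\mathcal F(x)\otimes L_\beta(y-x)$, extended by zero at $\infty$.

(1) Translate so that $a=0$. Near $y=0$, the family is locally topologically trivial except at $(x,y)=(0,0)$. Hence the nearby stalk of $\mathcal H^i(\mathcal W)$ maps to the vanishing cycles at this point, and $\gamma$ acts trivially on the kernel.

Near $0$, the sheaf $\mathcal F$ is an extension of $j_!Q$ by the constant sheaf $\mathcal F_0$, where $j$ is the inclusion of the punctured disc. The constant sheaf gives no vanishing cycles. The vanishing cycles are therefore the cohomology of a small disc with coefficients in $j_!Q(x)\otimes L_\beta(y-x)$. Substituting $x=yz$ shows that $\gamma$ acts on them as $\beta$ times the map induced by the monodromy automorphism of $Q$. Thus $P(\gamma/\beta)$ kills them.

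(2) Let $\Delta$ be a closed disc centered at $0$ with all singular points in its interior, and take $y\notin\Delta$. The cohomology of $\Delta$ is $R\Gamma(\Delta,\mathcal F)\otimes L_\beta(y)$, with scalar monodromy $\beta$.

Outside $\Delta$, the sheaf $\mathcal F$ is a sum of local systems of rank one with monodromies $\mu$. These extend to $\mathbb C^\times$. A local system on $\Delta-\{0\}$ has no cohomology with compact support, so we may replace the complement of $\Delta$ by $\mathbb C^\times$. Substituting $x=yz$ then shows that each summand contributes scalar monodromy $\mu\beta$. Since $\mu\beta\neq\beta$, the long exact sequence gives the assertion. ∎

*Proof of Claim 2.* We use induction on $m$. The case $m=1$ and the case $\ell\ne p$ were proved in Section 5. Let $m\geq2$. It suffices to treat a de Rham lisse sheaf $V$ of type $(m,e)$ on a dense open subset $U\subset\mathbb G_m$. Let $j:U\to\mathbb A^1$ be the inclusion.

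Since $q-1>2e$, we can choose $(q-1)$-th roots of unity $\alpha,\beta$ with
$$1\notin\alpha\Lambda,\qquad 1\notin\beta\Lambda\cup\alpha\beta\Lambda.$$
Put $\mathcal F=j_*(V\otimes L_\alpha)$ and $\mathcal W=\mathcal F*L_\beta$. They are admissible by Section 3.

Let $S\subset\mathbb G_m$ be the set of points where the monodromy of $V$ is not semi-simple, and let $P_S\in K[x]$ have simple zeros exactly on $S$. Dividing by the invariants shortens each unipotent Jordan block by one. By Lemma 6, the blocks of size greater than $1$ for $\mathcal W$ occur only on $S$, have eigenvalue $\beta$, and have size at most $m-1$.

The eigenvalues for $\mathcal W\otimes P_S^*L_{\beta^{-1}}$ lie in
$$\Lambda\cdot\{1,\alpha\}\cdot\{1,\beta\}\cdot\{1,\beta^{-1},\beta^{-\deg P_S}\}.$$
So this complex is of type $(m-1,12e)$, and it is good by induction. It follows that $t_{\mathcal W}\in\mathcal C(\mathbb A^1)$. Choose a formal $\mathbb C$-linear combination $\mathcal W_0$ of $\lambda_0$-adic sheaves with $t_{\mathcal W_0}=t_{\mathcal W}$.

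By induction, Claim 1 also holds for $m-1$. Let $\mathcal A$ be an admissible complex of depth $1$ with the same coefficient as $V$, and let $\mathcal A_0$ be a $\lambda_0$-adic complex with $t_{\mathcal A_0}=t_{\mathcal A}$. Then Claim 1 gives
$$T(\mathbb A^1,\mathcal W\otimes\mathcal A)=T(\mathbb A^1,\mathcal W_0\otimes\mathcal A_0).\tag{6.1}$$

For either coefficient, put $\Theta(\mathcal G)=L_{\alpha^{-1}}\otimes(\mathcal G*L_{\beta^{-1}})$. We show that $\Theta(\mathcal W)$ is good. Taking $\mathcal A=L_{\beta^{-1}}(y-x)$ in (6.1), for each $y\in K_\sigma$, gives
$$t_{\Theta(\mathcal W)}=t_{\Theta(\mathcal W_0)}.$$
Next, the projection formula gives $T(\mathbb A^1,\Theta(\mathcal G))=T(\mathbb A^1,\mathcal G\otimes\mathcal J)$, where
$$\mathcal J=R\,\mathrm{pr}_{x!}\big(L_{\alpha^{-1}}(y)\otimes L_{\beta^{-1}}(y-x)\big).$$
Substituting $y=xz$ shows that $\mathcal J|_{\mathbb G_m}$ is the tensor product of $L_{(\alpha\beta)^{-1}}$ with a geometrically constant complex. So $\mathcal J$ has depth $1$. Its trace function is independent of the coefficient, by Lemma 5 (1) on the fibers. Taking $\mathcal A=\mathcal J$ in (6.1) gives
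$$T(\mathbb A^1,\Theta(\mathcal W))=T(\mathbb A^1,\Theta(\mathcal W_0))=\int t_{\Theta(\mathcal W)}.$$
Thus $\Theta(\mathcal W)$ is good.

It remains to recover $V$. Let $\varepsilon$ be the stalk of $L_\beta$ at $-1$. For $y\ne0$, the map $x\mapsto x/(y-x)$ identifies $\mathbb A^1-\{0,y\}$ with $\mathbb G_m-\{-1\}$. Since $L_\beta$ has no cohomology with compact support, the complex $L_\beta*L_{\beta^{-1}}$ is $\varepsilon[-1]$ on $\mathbb G_m$. Its stalk at $0$ is $\varepsilon\otimes R\Gamma_c(\mathbb G_{m,\bar K},\bar{\mathbb Q}_p)$. By associativity of convolution, in the Grothendieck group of admissible complexes we have
$$[\Theta(\mathcal W)]=[\varepsilon(-1)\otimes L_{\alpha^{-1}}\otimes\mathcal F]-[\varepsilon\otimes R\Gamma_c(\mathbb A^1_{\bar K},\mathcal F)\otimes L_{\alpha^{-1}}].$$

Tensoring with a geometrically constant complex multiplies $t$ and $T$ by the same scalar. The last term is therefore good, and hence so is the first term on the right. On $U$, that term is $\varepsilon(-1)\otimes V$. Since $\mathrm{Tr}(\sigma|\varepsilon(-1))\neq0$, the sheaf $V$ is good. ∎

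Theorems 1 and 2 are now reduced to Proposition 1.

## 7. Shimura varieties

We need the following local constancy, whose proof is also given in Section 8.

**Proposition 2.** *Let $V$ be a lisse sheaf on a smooth variety $X$, de Rham if $\ell=p$. If $n(\sigma)>0$, the function $t_V$ is locally constant on $X(K)$.*

We also use the theorem of Kisin and Zhou.

(7.1) [KZ, Theorem 1.2] *Let $A$ be an abelian variety over a number field $F'\subset\mathbb C$, whose Galois representations take values in its Mumford–Tate group $H$. At a place of semi-stable reduction, the class of the associated $H$-valued Weil–Deligne representation is defined over $\mathbb Q$ and independent of $\ell$, including the residue characteristic.*

*Proof of the Corollary.* Fix $E\subset\mathbb C$ and use coefficients compatible with this embedding. The sheaves $V_w$ are direct summands of tensor constructions on the Tate module of the universal abelian scheme, so they are admissible. By Theorem 1, it is enough to prove that they are compatible on $M_K$, for all such coefficients.

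Let $n(\sigma)>0$ and $x\in M(K_\sigma)$. For each $\sigma$-extension $K'$, the points of $M(K')$ that are algebraic over $F$ are dense, as one sees in étale coordinates. By Proposition 2, we may assume that $x$ is algebraic. By (1.1), the abelian variety $A_x$ is defined and has semi-stable reduction over some $\sigma$-extension. Write this extension as a completion of a number field $F'\supset F$ over which $x$ is rational, and embed $F'$ in $\mathbb C$ over $F$.

The Mumford–Tate group $H$ of $A_x$ is a subgroup of $G$. By [D2], the Galois group of $F'$ acts on each space of Hodge tensors of weight $0$ through a finite group of rational automorphisms, independent of $\ell$. Since the level is neat, all their eigenvalues are $1$, so the action is trivial. The Galois representations $\rho_\ell$ of $A_x$ therefore take values in $H$. The stalk of $V_w$ at $x$ is $\xi\circ\rho_\ell$, and (7.1) gives the required equality of traces. ∎

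## 8. The trace formula on a semi-stable curve

*Proof of Proposition 1 for $\ell\neq p$.* Let $y\in Y(k)$ and put $U_y=U\times_{\mathcal X}\mathrm{Spec}\,\mathcal O^h_{\mathcal X,y}$. By (a), the kernel of $\pi_1(U_y)\to G_k$ acts on $V$ through a pro-$\ell$ group. By Abhyankar's lemma, it acts through $\mathbb Z_\ell(1)^r$ for some $r$. The action is unipotent, by Grothendieck's argument and smallness.

Hence $V|_{U_y}$ has a filtration whose graded pieces are pulled back from $\mathrm{Spec}\,k$. Let $t_V(y)$ be the trace of the geometric Frobenius on their sum. A point $x\in U(K_\sigma)$ specializing to $y$ factors through $U_y$, so $t_V(x)=t_V(y)$.

Let $j:U\to X$ be the inclusion. The same filtration shows that the trace of $\sigma$ on $R\Psi(j_!V)_y$ is $t_V(y)$ times the trace on $R\Psi(j_!\bar{\mathbb Q}_\ell)_y$. The latter complex vanishes on $\mathcal D$ and is $\bar{\mathbb Q}_\ell$ at the other smooth points. At a node, whose branches are rational, it has $\bar{\mathbb Q}_\ell$ in degree $0$ and $\bar{\mathbb Q}_\ell(-1)$ in degree $1$. Its trace is thus $m_y$.

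Through $G_{K_\sigma}\simeq G_k$, the complex $R\Psi(j_!V)$ descends to $Y$. Grothendieck's trace formula for it gives the assertion. ∎

For $\ell=p$, put $W=W(k)$ and $K_0=W[1/p]$. Let $W^0$ denote $W$ with the log structure defined by $\mathbb N\to W$, $1\mapsto0$. Let $\mathfrak X$ be a semi-stable $p$-adic formal scheme over $\mathcal O_K$, and give its closed fiber $Y$ the canonical log structure. Let $V$ be a $p$-adic local system with a lattice on the generic fiber, whose stalks at all classical points are semi-stable. We use two results.

(8.1) [GY, Theorem 1.1] *The local system $V$ is semi-stable. That is, it is associated with a finite locally free $F$-isocrystal $\mathcal E$ on the log crystalline site of $Y$.*

(8.2) [DDY, Theorem 1.1] *If $\mathfrak X$ is proper, the geometric étale cohomology $H^i$ of $V$ is semi-stable, and $D_{st}(H^i)\simeq H^i_{\mathrm{crys}}(Y/W^0,\mathcal E)$, compatibly with Frobenius.*

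The isocrystal and the isomorphism are functorial in $V$, and association is compatible with pull-back. Earlier forms of (8.2) are due to Faltings [Fa] and to Andreatta and Iovita [AI].

Assume that $\mathfrak X$ is strictly semi-stable and that $n(\sigma)=1$. Let $y\in Y(k)$ lie on $r$ components. Choose local equations for them, giving generators $e_1,\dots,e_r$ of the log structure at $y$. Lift $y$ to $W$ with the log structure $\mathbb N^r\to W$, $e_i\mapsto0$, and with the Frobenius $e_i\mapsto e_i^p$. Let $\mathcal E_y$ be the value of $\mathcal E$ on this lifting. It is a $\varphi$-module over $K_0$.

**Lemma 7.** *Let $K'$ be a $\sigma$-extension, and let $x\in\mathfrak X(\mathcal O_{K'})$ specialize to $y$. Then $D_{st}(V_x)\simeq\mathcal E_y$ as $\varphi$-modules, functorially in $V$. In particular, $t_V(x)$ depends only on $y$.*

*Proof.* The residue field of $K'$ is $k$. By (8.2) for $\mathrm{Spf}\,\mathcal O_{K'}$, the module $D_{st}(V_x)$ is the value of $x^*\mathcal E$ on $W^0$. Here the generator $e$ of the log structure corresponds to a uniformizer of $K'$.

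The morphism of log points induced by $x$ has the form $e_i\mapsto c_ie^{a_i}$, with $c_i\in k^\times$ and $a_i\ge1$. Its lifting $e_i\mapsto[c_i]e^{a_i}$ by Teichmüller representatives commutes with Frobenius. The crystal property gives the isomorphism. ∎

*Proof of Proposition 2.* For $\ell\neq p$, this is Kisin's local constancy theorem [Ki]. Let $\ell=p$ and $x\in X(K)$. By [Sz, Theorem 9.2], there are a closed polydisc $B$ centered at $x$ and a finite extension $L/K$ such that $V$ is semi-stable at all classical points of $B_L$. By (1.1), we may take $L$ to be a $\sigma$-extension over which $\sigma$ has degree one. Apply Lemma 7 to the smooth formal model of $B_L$. ∎

*Proof of Proposition 1 for $\ell=p$.* The first assertion is Lemma 7. Since $\mathcal D(K_\sigma)=\mathcal D(k)$, it is enough to prove the formula for $U=X$. Let $\mathcal E$ be associated with $V$ and put $\mathrm F=\varphi^f$. We show that
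$$\sum_i(-1)^i\mathrm{Tr}_{K_0}\big(q\mathrm F^{-1}\,\big|\,H^i_{\mathrm{crys}}(Y/W^0,\mathcal E)\big)=\sum_{y\in Y(k)}m_y\,\mathrm{Tr}_{K_0}(\mathrm F^{-1}|\mathcal E_y).\tag{8.3}$$

Since $Y$ is a curve, it has a log smooth formal lifting $\mathcal Y$ over $W^0$ [Ka, 3.14]. Locally, $\mathcal Y$ is étale over $\mathrm{Spf}\,W\langle u,v\rangle/(uv)$. It is the union of smooth liftings $\mathcal Y_a$ of the components $Y_a$. These meet along an étale lifting $\mathcal Z$ of the singular locus $Z$.

The crystalline cohomology is computed by the log de Rham complex $DR$ of $\mathcal E$ on $\mathcal Y$. Since $\mathcal E$ is locally free, we have an exact sequence of complexes
$$0\to DR\to\bigoplus_aDR|_{\mathcal Y_a}\to DR|_{\mathcal Z}\to0.\tag{8.4}$$
It is compatible with Frobenius. Indeed, local logarithmic liftings of Frobenius preserve the ideals $(u)$ and $(v)$. The Taylor isomorphisms and homotopies comparing two liftings are series in the logarithmic derivation, which also preserves these ideals.

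For the same reason, $\mathcal E|_{\mathcal Y_a}$ defines a log $F$-isocrystal $\mathcal E_a$ on $(Y_a,Z\cap Y_a)$ over $W$, with de Rham complex $DR|_{\mathcal Y_a}$. Its Frobenius structure makes it convergent, with nilpotent residues. Its restriction to $Y_a-Z$ is overconvergent, and $DR|_{\mathcal Y_a}$ computes the rigid cohomology of that restriction [Sh, §2.4]. By the trace formula [EL] and Poincaré duality [Ke], the alternating trace of $q\mathrm F^{-1}$ on the cohomology of the middle term of (8.4) is
$$\sum_{y\in(Y-Z)(k)}\mathrm{Tr}_{K_0}(\mathrm F^{-1}|\mathcal E_y).$$

For the last term, use the lifting $u\mapsto u^q$, $v\mapsto v^q$. At a non-rational node, $\mathrm F$ is semi-linear for a non-trivial automorphism of an unramified extension of $K_0$, so the trace is zero. At a rational node $y$, the complex is $\mathcal E_y\to\mathcal E_y\,d\log u$, and Frobenius multiplies $d\log u$ by $q$. The alternating trace of $q\mathrm F^{-1}$ is $(q-1)\mathrm{Tr}_{K_0}(\mathrm F^{-1}|\mathcal E_y)$. Subtracting these terms proves (8.3).

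Let $E/\mathbb Q_p$ be a finite field of coefficients for $V$. The same computation applies with $\mathrm F$ replaced by $a\mathrm F$, for any $a\in E^\times$. The trace form of $E$ is non-degenerate, so (8.2) and Lemma 7 give
$$q\sum_i(-1)^i\mathrm{Tr}(\sigma^{-1}|H^i(X_{\bar K},V))=\sum_{y\in Y(k)}m_y\,\mathrm{Tr}(\sigma^{-1}|V_{x_y}),$$
where $x_y\in X(K_\sigma)$ specializes to $y$. Apply this to $V^\vee$. By Poincaré duality, the left side becomes $T(X,V)$, and the right side becomes $\sum_ym_yt_V(y)$. ∎

This finishes the proofs of Theorems 1 and 2 and of the Corollary.

## References

[AI] F. Andreatta, A. Iovita, *Semistable sheaves and comparison isomorphisms in the semistable case*, arXiv:1212.3811.

[Be] L. Berger, *Représentations $p$-adiques et équations différentielles*, Invent. Math. 148 (2002).

[D1] P. Deligne, *Les constantes des équations fonctionnelles des fonctions $L$*, Lecture Notes in Math. 349 (1973).

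[D2] P. Deligne, *Hodge cycles on abelian varieties*, Lecture Notes in Math. 900 (1982).

[DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[DDY] H. Diao, Z. Duan, Z. Yao, *Logarithmic $A_{\rm inf}$-cohomology, Part II*, arXiv:2609.07737.

[DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).

[DMY] H. Diao, Y. S. Moon, Z. Yao, *A $p$-adic monodromy theorem for curves*, arXiv:2609.11106.

[EL] J.-Y. Étesse, B. Le Stum, *Fonctions $L$ associées aux $F$-isocristaux surconvergents I*, Math. Ann. 296 (1993).

[Fa] G. Faltings, *Almost étale extensions*, Astérisque 279 (2002).

[Fo] J.-M. Fontaine, *Représentations $\ell$-adiques potentiellement semi-stables*, Astérisque 223 (1994).

[Fu] K. Fujiwara, *Independence of $\ell$ for intersection cohomology (after Gabber)*, Adv. Stud. Pure Math. 36 (2002).

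[GY] H. Guo, Z. Yang, *Pointwise criteria of $p$-adic local systems*, arXiv:2409.19742.

[HL] E. Hrushovski, F. Loeser, *Monodromy and the Lefschetz fixed point formula*, Ann. Sci. École Norm. Sup. 48 (2015).

[Ka] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press (1989).

[Ke] K. Kedlaya, *Finiteness of rigid cohomology with coefficients*, Duke Math. J. 134 (2006).

[Ki] M. Kisin, *Local constancy in $p$-adic families of Galois representations*, Math. Z. 230 (1999).

[Kz] N. Katz, *Rigid local systems*, Ann. of Math. Studies 139 (1996).

[KZ] M. Kisin, R. Zhou, *Strongly compatible systems associated to semistable abelian varieties*, arXiv:2505.02165.

[LZ] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for $p$-adic local systems*, Invent. Math. 207 (2017).

[O] T. Ochiai, *$\ell$-independence of the trace of monodromy*, Math. Ann. 315 (1999).

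[Sa1] T. Saito, *Modular forms and $p$-adic Hodge theory*, Invent. Math. 129 (1997).

[Sa2] T. Saito, *Hilbert modular forms and $p$-adic Hodge theory*, Compositio Math. 145 (2009).

[Sh] A. Shiho, *Crystalline fundamental groups II: Log convergent cohomology and rigid cohomology*, J. Math. Sci. Univ. Tokyo 9 (2002).

[Sz] K. Shimizu, *A $p$-adic monodromy theorem for de Rham local systems*, Compositio Math. 158 (2022).

[Z] W. Zheng, *Sur l'indépendance de $\ell$ en cohomologie $\ell$-adique sur les corps locaux*, Ann. Sci. École Norm. Sup. 42 (2009).
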